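\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathcal A}
\newcommand{\heat}{\mathsf H}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\RCD}{\operatorname{RCD}}
\newcommand{\CAT}{\operatorname{CAT}}
\def\Xint#1{\mathchoice{\XXint\displaystyle\textstyle{#1}}%
{\XXint\textstyle\scriptstyle{#1}}{\XXint\scriptstyle\scriptscriptstyle{#1}}%
{\XXint\scriptscriptstyle\scriptscriptstyle{#1}}\!\int}
\def\XXint#1#2#3{{\setbox0=\hbox{$#1{#2#3}{\int}$}\vcenter{\hbox{$#2#3$}}\kern-.5\wd0}}
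\def\av{\Xint-}

\begin{document}

\begin{abstract}
We prove Rademacher's theorem for Lipschitz maps from PI spaces to $\RCD(K,N)$ spaces, to Alexandrov spaces with curvature bounded above or below, and to any space with a convex bicombing in which Lipschitz curves are differentiable almost everywhere. We also address the accessibility problem of Cheeger, Kleiner and Schioppa for blow-ups of PI spaces. Accessibility holds in analytic dimension one under a $(1,1)$-Poincar\'e inequality, and fails for some PI space of each higher analytic dimension.
\end{abstract}

\title[Differentiability and accessibility]{Rademacher's theorem for maps from PI spaces to metric spaces, and accessibility in blow-ups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

The theory of metric differentiation of Cheeger, Kleiner and Schioppa \cite{CKS} describes the blow-up of a Lipschitz map along a distinguished family of geodesics. This paper treats two problems that it leaves open. The first is to find the targets for which the description extends to all pairs of points. The second is to decide whether the distinguished geodesics connect the blow-up. We review the background, state the results, and then compare them with earlier work.

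\subsection*{Metric differentiation}
Kirchheim \cite{Kir} proved that near almost every point, the pullback of the distance under a Lipschitz map from $\R^n$ to a metric space is a seminorm to first order. Now let $(X,d,\mu)$ be a \emph{PI space}, that is, a complete doubling metric measure space with a $(1,p)$-Poincar\'e inequality for some $p<\infty$. By \cite{Che}, $X$ is covered up to a null set by charts $(U,\phi)$, $\phi:X\to\R^n$, with respect to which real valued Lipschitz functions are differentiable almost everywhere. The number $n$ is the \emph{analytic dimension} of the chart. Kirchheim's conclusion has an evident formulation in this setting.

\begin{definition}
Let $A\subset X$, and let $Z$ be a metric space. A map $F:A\to Z$ is \emph{differentiable} at $x\in A\cap U$ if there is a seminorm $\|\cdot\|_x$ on $\R^n$ such that, as $y,y'\to x$ in $A$,
\begin{equation}\label{eq:diff}
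d(F(y),F(y'))=\|\phi(y)-\phi(y')\|_x+o\big(d(x,y)+d(x,y')\big).
\end{equation}
\end{definition}

This fails for general $Z$, as the identity map of the Heisenberg group or of a Laakso space \cite{Laa} shows. The following substitute is proved in \cite{CKS}. At a generic point $x$, every blow-up $(Y,\hat\phi)$ of $(X,\phi)$ is a union of \emph{distinguished geodesics}. These are the unit speed geodesics $\ell:\R\to Y$ for which $\hat\phi\circ\ell$ is affine, with velocity a unit vector of $T_xX$. Each Lipschitz map $F$ determines a canonical seminorm, and the blow-up of $F$ obeys \eqref{eq:diff}, with no error term, for pairs of points on a common distinguished geodesic.

\subsection*{The differentiation theorem}
A \emph{convex bicombing} on $Z$ is a choice of constant speed geodesics $\sigma_{zz'}:[0,1]\to Z$ from $z$ to $z'$, for all $z,z'\in Z$, which is closed under passing to subsegments, and for which every function $t\mapsto d(\sigma_{zz'}(t),\sigma_{ww'}(t))$ is convex \cite{DL}. We call a curve $c$ in such a space \emph{differentiable at $t$} if for every $\eps>0$ there are $\rho>0$ and $q^+,q^-\in Z$ with
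\begin{equation}\label{eq:curve}
d\big(c(t\pm s),\sigma_{c(t)q^\pm}(s/\rho)\big)\le\eps s\qquad(0\le s\le\rho).
\end{equation}

\begin{theorem}\label{thm:main}
Let $X$ be a PI space, let $A\subset X$ be measurable, and let $F:A\to Z$ be Lipschitz. Assume that $Z$ is one of the following:
\begin{enumerate}
\item[(a)] an $\RCD(K,N)$ space with $N<\infty$, for instance a Ricci limit space;
\item[(b)] a complete length space with curvature bounded below, of any dimension;
\item[(c)] a space with a convex bicombing, in which every Lipschitz curve is differentiable almost everywhere;
\item[(d)] a space with curvature bounded above, i.e.\ a locally $\CAT(\kappa)$ space.
\end{enumerate}
Then $F$ is differentiable at almost every $x\in A$, and $\|\cdot\|_x$ is the canonical seminorm of \cite{CKS}. In cases (a), (b) and (d), it satisfies the parallelogram law.
\end{theorem}

In (a) we assume no relation between $F_\#\mu$ and the measure of $Z$. The image of $F$ may lie in the singular set, which can have larger Hausdorff dimension than the regular set \cite{PW}.

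Case (c) says that, in the presence of convexity, Rademacher's theorem for the line implies Rademacher's theorem for every PI space. For Banach spaces its hypothesis is the Radon--Nikod\'ym property, and the conclusion is due to Cheeger and Kleiner \cite{CK}. It also applies to all uniformly convex Busemann spaces (Lemma \ref{lem:uc}). In this case $X$ cannot be replaced by an arbitrary differentiability space, even for Banach targets; see \cite{BW,CES}.

\subsection*{Applications to embedding}
If $F$ is bilipschitz, then \eqref{eq:diff} gives $|\phi(y)-\phi(x)|\ge c(x)\,d(x,y)$ for $y\in A$ near $x$, with $c(x)>0$. As in \cite{CDJPS}, a countable decomposition and the absolute continuity of $\phi_\#(\mu|_U)$ \cite{DMR} then give the following.

\begin{corollary}
A measurable subset of a PI space that admits a bilipschitz embedding in a space as in Theorem \ref{thm:main} is rectifiable.
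\end{corollary}

For example, a PI space that is bilipschitz to a subset of a Ricci limit space is rectifiable, wherever that subset lies.

\subsection*{Accessibility}
In a Carnot group, any two points are joined by a bounded number of segments of horizontal lines. It is suggested in the introduction of \cite{CKS} that the geodesics carrying the blown-up Alberti representations of a PI space, all of which are distinguished, might have similar accessibility properties. For the family of all distinguished geodesics we prove the following.

\begin{theorem}\label{thm:access}
\mbox{}
\begin{enumerate}
\item Let $X$ be a PI space with $p=1$, and let $(U,\phi)$ be a chart of dimension one. There is a constant $N_0$ such that for almost every $x\in U$, any two points $y,y'$ of any blow-up at $x$ are joined by at most $N_0$ segments of distinguished geodesics, each of length at most $N_0\,d(y,y')$.
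\item For every $n\ge2$ there is a compact Ahlfors $(n+1)$-regular PI space with a global chart of dimension $n$ and the following property. At almost every point, some blow-up carries a nonconstant Lipschitz function that is constant on every distinguished geodesic.
\end{enumerate}
\end{theorem}

Part (1) applies, for instance, to the spaces of \cite{Laa,KS}. Part (2) shows that accessibility fails for general PI spaces, even in an approximate sense. Our examples have $p=4$. We do not know whether they can be found with $p=1$, or whether (1) holds for $p>1$.

\subsection*{Discussion of the proofs}
By Theorem \ref{thm:access}(2), one cannot prove Theorem \ref{thm:main} by following distinguished geodesics in the blow-up. Instead we find a flat in the blow-up of $Z$, and approximate the distance from this flat by functions on $X$ with small differential. The Poincar\'e inequality then confines the blow-up of $F$ to the flat.

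Under a lower curvature bound (Section \ref{sec:lower}), the flat comes from the splitting theorem. The approximation comes from Kirszbraun's theorem, for which we obtain an asymptotic substitute in $\RCD$ spaces by using the heat flow. For convex targets (Section \ref{sec:convex}), each direction in the chart gives an isometric flow. The main point is that convexity in \emph{all} directions forces these flows to commute. Theorem \ref{thm:access} is proved in Sections \ref{sec:one} and \ref{sec:example}.

\subsection*{Further discussion}
For Alexandrov targets, Pauls \cite{Pau} treated Carnot group domains, and \cite[Sec.~9]{CKS} treats certain inverse limits of graphs. Embeddings of sub-Riemannian manifolds in $\RCD$ spaces are studied in \cite{HS}. For the identity map of an $\RCD$ space, Theorem \ref{thm:main} amounts to the rectifiability theorem of \cite{MN}. A one-point form of \eqref{eq:diff} was introduced in \cite{CDJPS}. Splittings of blow-ups inside linear targets appear in \cite{DE,CES}, and \cite{CES} proves that a differentiability space embedded in a Banach space with the Radon--Nikod\'ym property is rectifiable.

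The parallelogram law in Theorem \ref{thm:main} is closely related to the universal infinitesimal Hilbertianity proved in \cite{DGPS,NPS}, and the use of the splitting theorem in Lemma \ref{lem:linear} is in the spirit of \cite{NPS}. Those results control $F$ along curves only. Differentiability of curves in spaces with curvature bounds is studied in \cite{Lyt}. The example in Section \ref{sec:example} adapts Laakso's gluing construction.

\section{Preliminaries}\label{sec:prelim}

\subsection{Standing assumptions}
Balls are closed, and $\Lip u$ is the upper pointwise Lipschitz constant. The Poincar\'e inequality states that for Lipschitz $u$,
\[
\av_{B(x,r)}|u-u_{B(x,r)}|\,d\mu\le Cr\Big(\av_{B(x,\lambda r)}(\Lip u)^p\,d\mu\Big)^{1/p}.
\]
We rescale $X$ so that $F$ is $1$-Lipschitz. After a countable decomposition, it suffices to prove Theorem \ref{thm:main} at almost every point of a compact set $U\subset A$ with the following properties: $(U,\phi)$ is a chart, and for some $M\ge1$ the map $\phi$ is $M$-Lipschitz and $\Lip(\xi\circ\phi)\ge|\xi|/M$ on $U$ for all $\xi\in(\R^n)^*$. Thus
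\begin{equation}\label{eq:M}
M^{-1}|dh|\le\Lip h\le M|dh|
\end{equation}
at every point of $U$ where $h$ is differentiable. A Lipschitz function on a subset of $U$ will be extended to $X$ with the same Lipschitz constant. Almost everywhere on that subset, its differential does not depend on the extension.

Fix a countable dense set $D\subset U$, and put $\varrho_w=d(F(\cdot),F(w))$. The canonical seminorm is
\[
\|v\|_z=\sup_{w\in D}|d\varrho_w(z)v|\qquad(v\in\R^n,\ \text{a.e. }z\in U).
\]
We write $e_1,\dots,e_n$ for the standard basis of $\R^n$.

\subsection{Blow-ups}
Let $x$ be a density point of $U$, and let $r_j\to0$. We write $d_j=d/r_j$ on both $X$ and $Z$, and
\[
\mu_j=\frac{\mu}{\mu(B(x,r_j))},\qquad\phi_j=\frac{\phi-\phi(x)}{r_j},\qquad B_j(R)=B(x,Rr_j).
\]
For functions indexed by $j$, Lipschitz constants refer to $d_j$ and differentials to $\phi_j$. After passing to a subsequence, $(X,d_j,\mu_j,\phi_j,x)$ converges in the measured Gromov--Hausdorff sense to a \emph{blow-up} $(Y,d,\nu,\hat\phi,o)$. The space $Y$ is proper, and $\nu$ is doubling with full support.

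Fix a nonprincipal ultrafilter $\omega$, and let $(W,w_0)$ be the ultralimit of the spaces $Z_j=(Z,d_j,F(x))$. We also regard $Y$ as an ultralimit, and write $[z_j]$ for the point represented by a sequence. We will use the following consequence of the doubling property: if $\mu_j(B_j(R)\setminus\Omega_j)\to0$ for every $R$, then every point of $Y$ has a representative with $z_j\in\Omega_j$. In particular, $G[z_j]=[F(z_j)]$, $z_j\in U$, defines a $1$-Lipschitz map $G:Y\to W$.

\subsection{Results on differentiability spaces}
The set $U$ is itself a differentiability space, so the following known results apply to it.

\begin{theorem}\label{thm:known}
\mbox{}
\begin{enumerate}
\item Let $B\subset U$ be a Borel set with $\mu(B)>0$, let $e$ be a unit vector, and let $\eps>0$. There are a compact set $C\subset\R$ of positive measure and a $2M$-Lipschitz map $\gamma:C\to B$ with $|(\phi\circ\gamma)'-e|\le\eps$ almost everywhere.
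\item If $h:Z\to\R$ is $1$-Lipschitz, then for almost every $z\in U$ we have $|d(h\circ F)(z)v|\le\|v\|_z$ for all $v$.
\item For almost every $x\in U$, every blow-up at $x$, every $y\in Y$ and every $v\in\R^n$, there is a geodesic $\ell:\R\to Y$ of speed $\|v\|_{T_xX}$ with $\ell(0)=y$ and
\[
\hat\phi(\ell(t))=\hat\phi(y)+tv,\qquad d(G\ell(s),G\ell(t))=\|v\|_x\,|s-t|.
\]
\item If the functions $g_m$ are uniformly Lipschitz and converge uniformly to $0$, then $\int_Udg_m\,d\mu\to0$.
\end{enumerate}
\end{theorem}

For (1), take a $(1,2)$-bilipschitz Alberti representation in the direction of a narrow cone around $e$; see \cite{Bat} and \cite[Secs.~2.3--2.4]{CKS}. Almost everywhere along almost every fragment, the metric speed is $\|\gamma'\|_{TX}\le M|(\phi\circ\gamma)'|$ \cite[Secs.~4 and 6.1]{CKS}. Restrict a fragment to a compact subset of $\gamma^{-1}(B)$ on which $(\phi\circ\gamma)'$ is almost constant, and rescale time. Parts (2) and (3) are in Sections 8.1 and 8.3 of \cite{CKS}; the geodesics pass through every point because $\nu$ has full support. Part (4) is the weak* continuity of the differential \cite[Thm.~4.1]{Sch}.

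\subsection{Two lemmas}
The first lemma is an asymptotic integration by parts.

\begin{lemma}\label{lem:div}
The following holds for almost every $x\in U$. If $r_j\to0$, and $g_j:X\to\R$ are uniformly bounded, uniformly Lipschitz, and zero outside $B_j(R)$, then $\int_Udg_j\,d\mu_j\to0$.
\end{lemma}

\begin{proof}
Otherwise, by doubling and scaling, there are $c>0$, an index $i$, and a set $B\subset U$ of outer measure $2b>0$ with the following property. Each $x\in B$ is the center of arbitrarily small balls $B(x,r)$ for which there is a $1$-Lipschitz function $g$, zero outside the ball, with
\[
|g|\le r,\qquad\int_Udg(e_i)\,d\mu\ge c\,\mu(B(x,r)).
\]
By the Vitali covering theorem, we can choose finitely many disjoint such balls with radii less than $1/m$ and total measure at least $b$. The sum $g_m$ of the corresponding functions is $2$-Lipschitz, $|g_m|\le1/m$, and $\int_Udg_m(e_i)\,d\mu\ge cb$. This contradicts Theorem \ref{thm:known}(4).
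\end{proof}

We call $x$ \emph{generic} if it satisfies Theorem \ref{thm:known}(3) and Lemma \ref{lem:div}, if it is a density point of $U$ and a Lebesgue point of each function $z\mapsto\|e_i\|_z$, and if every $\varrho_w$, $w\in D$, is differentiable at $x$. Almost every point of $U$ is generic.

\begin{lemma}\label{lem:const}
Let $\Delta:Y\to\R$ be continuous. Suppose that there is a $C_0$ such that for all $R\ge1$ and $\eps>0$ there are functions $u_j:U\cap B_j(R+1)\to\R$, which are $C_0$-Lipschitz for $\omega$-almost every $j$, whose ultralimit $u$ satisfies $|u-\Delta|\le\eps$ on $B(o,R)$, and for which
\[
\lim_\omega\int_{U\cap B_j(R)}|du_j|\,d\mu_j\le\eps.
\]
Then $\Delta$ is constant.
\end{lemma}

\begin{proof}
Since $\mu_j(B_j(R)\setminus U)\to0$, \eqref{eq:M} gives
$\lim_\omega\int_{B_j(R)}(\Lip u_j)^p\,d\mu_j\le MC_0^{p-1}\eps$.
Apply the Poincar\'e inequality on $B_j(R/\lambda)$ and pass to the limit. With $B=B(o,R/2\lambda)$ we get
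\[
\int_B\int_B|u(y)-u(y')|\,d\nu\,d\nu\le C\eps^{1/p},
\]
where $C$ does not depend on $\eps$. Letting $\eps\to0$ shows that $\Delta$ is constant on $B$.
\end{proof}

To prove that $F$ is differentiable at $x$, it is enough to show that every sequence $r_j\to0$ has a subsequence for which
\begin{equation}\label{eq:goal}
d(G(y),G(y'))=\|\hat\phi(y)-\hat\phi(y')\|_x\qquad(y,y'\in Y).
\end{equation}
Indeed, if \eqref{eq:diff} fails along $y_j,y_j'\in A$, take $r_j=d(x,y_j)+d(x,y_j')$. Both points lie within $o(r_j)$ of $U$, so \eqref{eq:goal} fails for $[y_j]$ and $[y_j']$.

\section{Targets with a lower curvature bound}\label{sec:lower}

In this section we prove cases (a) and (b) of Theorem \ref{thm:main}. In case (b) we replace $Z$ by an ultrapower, so that it is geodesic. In case (a) the measure has full support, as usual. We may assume that the curvature bound is negative.

\subsection{Blow-ups of the target}
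\begin{lemma}\label{lem:target}
After passing to a subsequence of $(r_j)$, the following hold.
\begin{enumerate}
\item Given finitely many geodesic lines through $w_0$, there is an isometric splitting $W=\R^k\times W'$, with $w_0=(0,w')$, such that the lines lie in $\R^k\times\{w'\}$ and span it.
\item Let $\Psi:W\to\R^l$ be $1$-Lipschitz, let $Q\subset B(w_0,R-1)$ be compact, and let $\eps>0$. There are maps $\Psi_j$ from the $R$-ball about $F(x)$ in $Z_j$ to $\R^l$, which are $(1+\eps)$-Lipschitz for $\omega$-almost every $j$, and whose ultralimit is within $\eps$ of $\Psi$ on $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (b), $W$ is a complete geodesic space of nonnegative curvature. In case (a), we pass to a subsequence along which the $Z_j$, with normalized measures, converge inside a proper metric space. The limit is $W$, and it is an $\RCD(0,N)$ space \cite{GMS}.

(1) In both classes a line splits off a factor $\R$, and the other factor is a point or again belongs to the class \cite{AKP,Gig}. A line in a product projects to a line or a point in each factor, so we can treat the given lines one at a time. Finally we reduce the Euclidean factor to the span of the lines.

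(2) We may assume that $\Psi(w_0)=0$, and it suffices to prove the claim with $3\eps$ in place of $\eps<1$.

\emph{Case (b).} The space $Z_j$ has curvature at least $\kappa_j<0$, where $\kappa_j\to0$. Identify $\R^l$ with the $l$-dimensional model space $\mathbb H_j$ of curvature $\kappa_j$ by an exponential map. This map is $(1+o(1))$-Lipschitz on bounded sets, and its inverse is $1$-Lipschitz. Choose representatives $(w_j)$ for the points $w$ of a finite $\eps$-net in $Q$. For $\omega$-almost every $j$, the map $w_j\mapsto\Psi(w)\in\mathbb H_j$ is $(1+\eps)$-Lipschitz. By the Kirszbraun theorem of Lang and Schroeder \cite{LS}, a $1$-Lipschitz map from a subset of a geodesic space of curvature at least $\kappa_j$ to $\mathbb H_j$ has a $1$-Lipschitz extension to the whole space. Applying this to $(Z,(1+\eps)d_j)$ gives $\Psi_j$.

\emph{Case (a).} Compose $\Psi$ with the nearest point projection to the ball of radius $R$, and multiply by a slowly varying cutoff function. This gives a compactly supported $(1+\eps)$-Lipschitz map $f:W\to\R^l$ that agrees with $\Psi$ on $B(w_0,R)$. Extend $f$ to a compactly supported Lipschitz map on the ambient space. Let $\heat^j_t$ and $\heat_t$ be the heat semigroups of $Z_j$ and $W$, and put $K_j=Kr_j^2$. Fix $t>0$ so small that $|\heat_tf-f|\le\eps$ on $Q$.

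Let $g=\langle\xi,f\rangle$, where $|\xi|=1$. The Bakry--\'Emery condition implies the local Poincar\'e inequality and its reverse \cite[Cor.~2.3]{AGS}, which give
\begin{align}
\frac{e^{2K_jt}-1}{K_j}\,|\nabla\heat^j_tg|^2&\le\heat^j_t(g^2)-(\heat^j_tg)^2&&\text{on }Z_j,\label{eq:rev}\\
\heat_t(g^2)-(\heat_tg)^2&\le2t\,\heat_t(|\nabla g|^2)\le2t(1+\eps)^2&&\text{on }W.\label{eq:loc}
\end{align}
The heat kernels of $Z_j$ converge to that of $W$, locally uniformly in space \cite{AHT}. Hence the right side of \eqref{eq:rev} converges to the left side of \eqref{eq:loc}, uniformly on bounded sets and in $\xi$. The coefficient in \eqref{eq:rev} tends to $2t$. So for large $j$ and all $\xi$, we have $|\nabla\heat^j_tg|\le1+2\eps$ almost everywhere on the $4R$-ball. By the Sobolev-to-Lipschitz property, applied locally, $\Psi_j=\heat^j_tf$ is $(1+2\eps)$-Lipschitz on the $R$-ball. Its limit is $\heat_tf$.
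\end{proof}

\subsection{The linear part of the blow-up}
Let $x$ be generic. Given a splitting $W=\R^k\times W'$, we write $b:W\to\R^k$ for the projection.

\begin{lemma}\label{lem:linear}
There are a splitting $W=\R^k\times W'$ and a linear map $L:\R^n\to\R^k$ such that $b\circ G=L\circ\hat\phi$, and $|Lv|=\|v\|_x$ for all $v$.
\end{lemma}

\begin{proof}
For $v\in\R^n$, let $\ell_v$ be a geodesic through $o$ as in Theorem \ref{thm:known}(3). Let $V$ be a finite set of vectors with $\|v\|_x>0$. Apply Lemma \ref{lem:target}(1) to the lines $G\ell_v$, $v\in V$. Then $G\ell_v(t)=(t\theta_v,w')$, where $|\theta_v|=\|v\|_x$ and the $\theta_v$ span $\R^k$.

For $w\in D$, the functions $d_j(F(w),\cdot)-d_j(F(w),F(x))$ have a $1$-Lipschitz ultralimit $\beta_w:W\to\R$, and $\beta_w\circ G=d\varrho_w(x)\circ\hat\phi$. Given $v\in V$, choose $w_i\in D$ and signs such that $\pm d\varrho_{w_i}(x)v\to\|v\|_x$. Let $\beta$ be the pointwise ultralimit of $\pm\beta_{w_i}$. Then $\beta$ is $1$-Lipschitz, $\beta\circ G$ is a linear function of $\hat\phi$, and $\beta(t\theta_v,w')=t|\theta_v|$. Letting $t\to\pm\infty$ in
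\[
\big|\beta(\cdot)-t|\theta_v|\big|\le d\big(\cdot,(t\theta_v,w')\big)
\]
gives $\beta=\langle\theta_v/|\theta_v|,b\rangle$. As the $\theta_v$ span, $b\circ G=L\circ\hat\phi$ for a linear map $L$. Evaluating along the geodesics $\ell_v$ gives $|Lv|\le\|v\|_x$ for all $v$, with equality for $v\in V$.

Since $V$ was arbitrary, $\|\cdot\|_x$ satisfies the parallelogram law. Now let $V$ be an orthonormal basis for a complement of its kernel. A contraction of Euclidean spaces that preserves the lengths of an orthonormal basis is an isometric embedding. Hence $|Lv|=\|v\|_x$ for all $v$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}, cases (a) and (b)}
Use the splitting from Lemma \ref{lem:linear}, and let $\delta:W\to\R$ be the distance from $\R^k\times\{w'\}$. If $\Delta=\delta\circ G$ is constant, then it vanishes, and \eqref{eq:goal} follows.

The map $(b,\delta):W\to\R^{k+1}$ is $1$-Lipschitz. Given $R\ge1$ and $\eps\in(0,1)$, apply Lemma \ref{lem:target}(2) to it, with $Q=G(B(o,R+2))$ and radius $R+3$. Write $\Psi_j\circ F=(b_j,u_j)$ on $U\cap B_j(R+2)$. Fix $e\in\{e_1,\dots,e_n\}$. Applying Theorem \ref{thm:known}(2) to countably many linear functionals of $\Psi_j$, we get
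\[
|db_j(z)e|^2+|du_j(z)e|^2\le(1+\eps)^2\|e\|_z^2
\]
for almost every $z\in U\cap B_j(R+1)$. Put $g_j=\langle Le,L\phi_j-b_j\rangle$. Then $|db_j(e)|^2\ge|Le|^2-2\,dg_j(e)$, so
\begin{equation}\label{eq:energy}
|du_j(z)e|^2\le(1+\eps)^2\|e\|_z^2-\|e\|_x^2+2\,dg_j(z)e.
\end{equation}
The $g_j$ are uniformly Lipschitz, and $\lim_\omega\sup|g_j|\le|Le|\,\eps$ by Lemma \ref{lem:linear}. Let $\chi_j:X\to[0,1]$ be $1$-Lipschitz, equal to $1$ on $B_j(R)$ and to $0$ outside $B_j(R+1)$. By Lemma \ref{lem:div} applied to $\chi_jg_j$,
\[
\lim_\omega\int_U\chi_j\,dg_j(e)\,d\mu_j=-\lim_\omega\int_Ug_j\,d\chi_j(e)\,d\mu_j\le C\eps,
\]
with $C$ independent of $\eps$. Integrate \eqref{eq:energy} against $\chi_j\mu_j$, and use that $x$ is a Lebesgue point of $\|e\|_z$. This gives
\[
\lim_\omega\int_{U\cap B_j(R)}|du_j|^2\,d\mu_j\le C'\eps.
\]
The $u_j$ are $2$-Lipschitz, and their ultralimit is within $\eps$ of $\Delta$ on $B(o,R)$. By Lemma \ref{lem:const}, $\Delta$ is constant.\qed

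\section{Convex targets}\label{sec:convex}

In this section we prove cases (c) and (d). Fix a countable set $E\subset\R^n$ of unit vectors, no two proportional, which contains $e_1,\dots,e_n$ and for which the cone $V=\R E$ is dense in $\R^n$.

\subsection{A criterion for flows to commute}
\begin{proposition}\label{prop:commute}
Let $W_0$ be a complete metric space. For each $e\in E$, let $(T^{te})_{t\in\R}$ be a one-parameter group of isometries of $W_0$. Assume that for all $w,w'\in W_0$:
\begin{enumerate}
\item[(i)] the function $(s,t)\mapsto d(T^{se}w,T^{te'}w')$ is convex on $\R^2$, for all $e,e'\in E$;
\item[(ii)] there is a $\xi\in(\R^n)^*$ with $|\xi|\le M$ such that
\[
d(T^vw,w')\ge d(w,w')+\xi(v)\qquad(v\in V).
\]
\end{enumerate}
Then $v\mapsto T^v$ extends to an isometric action of the group $\R^n$, and its orbit maps are $M$-Lipschitz.
\end{proposition}

\begin{proof}
\emph{Step 1.} We claim that for all $w,w'$ there is a $\xi$ with $|\xi|\le M$ and
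\begin{equation}\label{eq:sub}
d(T^vw,T^{v'}w')\ge d(w,w')+\xi(v-v')\qquad(v,v'\in V).
\end{equation}
Fix $w'$. Let $O_e$ be the set of $w$ for which the convex function $t\mapsto d(T^{te}w,w')$ is differentiable at $0$, that is, for which
\[
\inf_{t>0}t^{-1}\big(d(T^{te}w,w')+d(T^{-te}w,w')-2d(w,w')\big)=0.
\]
This is a $G_\delta$ set. It is dense, because the orbits of $T^{te}$ are continuous by (i), and $T^{te}w\in O_e$ for all but countably many $t$. By Baire's theorem, $\bigcap_eO_e$ is dense.

Let $w\in\bigcap_eO_e$, and take $\xi$ from (ii). Since $d(w,T^{te'}w')=d(T^{-te'}w,w')$, the function in (i) has partial derivatives $\xi(e)$ and $-\xi(e')$ at the origin. Being convex, it is differentiable there and lies above its tangent plane. This is \eqref{eq:sub}. The case of general $w$ follows by density, and by compactness of the set $\{|\xi|\le M\}$.

\emph{Step 2.} Apply \eqref{eq:sub} to the points $T^vw,T^{v'}w$ and the vectors $-v,-v'$. This gives $d(T^vw,T^{v'}w)\le M|v-v'|$. Hence $T^v$ extends continuously to all $v\in\R^n$. The extensions are isometries, $T^{-v}=(T^v)^{-1}$, and \eqref{eq:sub} holds for all $v,v'\in\R^n$.

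\emph{Step 3.} Fix $w,w'$, and put $k(a,b)=d(T^aw,T^bw')$ for $a,b\in\R^n$. Given $(a,b)$, let $\xi$ be the covector in \eqref{eq:sub} for the points $w_1=T^aw$ and $w_1'=T^bw'$. For $u\in\R^n$,
\begin{align*}
k(a+u,b)&=d(w,T^{-a-u}w_1')=d(T^{-a}w_1,T^{-a-u}w_1')\ge k(a,b)+\xi(u),\\
k(a,b+u)&=d(T^{-b-u}w_1,w')=d(T^{-b-u}w_1,T^{-b}w_1')\ge k(a,b)-\xi(u).
\end{align*}
So $\nabla_ak+\nabla_bk=0$ wherever the Lipschitz function $k$ is differentiable. It follows that $k(a+u,b+u)=k(a,b)$ for all $a,b,u$. Taking $w'=T^aw$ and $b=0$, we get $d(T^{a+u}w,T^uT^aw)=0$.
\end{proof}

\subsection{Flows on the blow-up}
Now let $Z$ be as in (c). Write $E$ as an increasing union of finite sets $E_m$, $m\ge2$.

A \emph{label} is a tuple $\tau=(\rho,\rho',q^+,q^-)$, with $\rho,\rho'$ positive rationals and $q^\pm\in F(D)$. Fix $m$ and $e\in E_m$. Consider a $2M$-Lipschitz map $\gamma:C\to U$, with $C\subset\R$ compact. Extend $F\circ\gamma$ to a $2M$-Lipschitz curve $c:\R\to Z$, using the bicombing on the gaps of $C$. Let $S=S(\gamma,\tau)$ be the closed set of those $t\in C$ at which \eqref{eq:curve} holds with $\eps=1/m$. Let $\A(m,e,\tau)$ be the set of all points $\gamma(t)$, over all such $\gamma$ and all $t\in S$, for which $(\phi\circ\gamma)'(t)$ exists and
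\begin{equation}\label{eq:good}
|(\phi\circ\gamma)'(t)-e|\le\frac1m,\qquad\big|[t-s,t+s]\setminus S\big|\le\frac sm\quad(0<s\le\rho').
\end{equation}
We do not claim that this set is measurable. Choose a Borel hull $\tilde\A(m,e,\tau)\subset U$, that is, a Borel superset of least measure. Every subset of the hull with positive measure meets $\A(m,e,\tau)$.

\begin{lemma}
For each $m$ and $e\in E_m$, the sets $\tilde\A(m,e,\tau)$ cover almost all of $U$.
\end{lemma}

\begin{proof}
If not, Theorem \ref{thm:known}(1) gives a map $\gamma$ into the complement of these sets, with $|C|>0$ and $|(\phi\circ\gamma)'-e|\le1/m$ almost everywhere. Let $t\in C$ be a density point of $C$ at which $c$ is differentiable. By passing to subsegments, we get \eqref{eq:curve} with $\eps=1/4m$ for every small $\rho$, and then $d(q^\pm,c(t\pm\rho))\le\rho/4m$. For small $\rho$ the points $c(t\pm\rho)$ lie within $\rho/4m$ of points of $F(D)$. By convexity, replacing $q^\pm$ by these points preserves \eqref{eq:curve} with $\eps=1/m$.

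So almost every $t\in C$ lies in one of the countably many sets $S(\gamma,\tau)$. Almost every such $t$ is a density point of that set, so \eqref{eq:good} holds for some $\rho'$. Thus $\gamma$ meets some $\A(m,e,\tau)$, a contradiction.
\end{proof}

Let $x$ be a generic point which, for every $m$ and $e\in E_m$, is a density point of some $\tilde\A(m,e,\tau)$, and fix such labels. Almost every $x\in U$ has this property. Given $r_j\to0$, choose $m_j\to\infty$ so slowly that for large $j$:
\begin{itemize}
\item $m_jr_j\le\min(\rho,\rho')$ for the labels chosen for $m_j$ and all $e\in E_{m_j}$;
\item the intersection $\Omega_j$ of the corresponding hulls has $\mu_j(B_j(m_j)\setminus\Omega_j)\le1/m_j$.
\end{itemize}
For $e\in E_{m_j}$, let $\A_j^e$ be the chosen set and $(\rho_j,\rho_j',q_j^+,q_j^-)$ its label; the label depends on $e$. Every point of $Y$ has a representative in $\A_j^e$, and also one in any full measure subset of $\Omega_j$. For $0\le s\le m_j$ define
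\[
T_j^{\pm se}:Z\to Z,\qquad T_j^{\pm se}w=\sigma_{wq_j^\pm}(sr_j/\rho_j).
\]
These maps are $1$-Lipschitz by convexity. On $\A_j^e$ we have $d(F(\cdot),q_j^\pm)\le(2M+1)\rho_j$, and $r_j=o(\rho_j)$. So the maps preserve $d_j$-bounded sequences, and induce $1$-Lipschitz maps $T^v:W\to W$, $v\in V$. Convexity of the bicombing also shows that
\begin{equation}\label{eq:forward}
s\mapsto d(T^{sv}w,T^{sv'}w')\quad\text{is convex on }[0,\infty)
\end{equation}
for all $v,v'\in V$ and $w,w'\in W$.

\begin{lemma}\label{lem:grad}
Let $w\in Z$ and $h=d_j(F(\cdot),w)$. For almost every $z\in\Omega_j$, all $e\in\pm E_{m_j}$, and all $0<s\le m_j$,
\begin{equation}\label{eq:grad}
dh(z)e\le\frac{d_j(T_j^{se}F(z),w)-h(z)}s+\frac{M+1}{m_j}.
\end{equation}
\end{lemma}

\begin{proof}
We treat $e\in E_{m_j}$; the other sign is symmetric. Let $z=\gamma(t)\in\A_j^e$ be a point where $h$ is differentiable. The function $g(s)=d_j(T_j^{se}F(z),w)$ is convex. By \eqref{eq:curve}, $h(\gamma(t+sr_j))\le g(s)+s/m_j$ when $t+sr_j\in C$, and by \eqref{eq:good} this occurs for arbitrarily small $s>0$. Hence
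\[
dh(z)(\phi\circ\gamma)'(t)\le g'(0^+)+\frac1{m_j}\le\frac{g(s)-g(0)}s+\frac1{m_j}.
\]
Since $|dh(z)|\le M$, \eqref{eq:grad} follows from \eqref{eq:good}. The set where \eqref{eq:grad} holds for all $s$ is Borel, and contains $\A_j^e$ up to a null set. So it contains almost all of the hull.
\end{proof}

\begin{lemma}\label{lem:action}
The maps $T^v$ preserve the closure $W_0$ of $G(Y)$, and on $W_0$ they extend to an isometric action of $\R^n$ with $M$-Lipschitz orbit maps.
\end{lemma}

\begin{proof}
Let $y\in Y$ and $e\in E$, and represent $y$ by points $\gamma_j(t_j)\in\A_j^e$, with associated curves $c_j$ and sets $S_j$. Put $\bar c(t)=[c_j(t_j+tr_j)]$. By \eqref{eq:good}, for each $t$ there are $t_j'\in S_j$ within $o(r_j)$ of $t_j+tr_j$. Hence $\bar c(t)\in G(Y)$, and \eqref{eq:curve} at $t_j'$ gives
\[
T^{se}\bar c(t)=\bar c(t+s)\qquad(s,t\in\R).
\]
Since $\bar c(0)=G(y)$, the maps $T^{se}$ form a one-parameter group on $G(Y)$, and so on $W_0$. They are $1$-Lipschitz, so they are isometries of $W_0$. By \eqref{eq:forward} and the group law, the function in Proposition \ref{prop:commute}(i) is convex on every ray, and therefore convex.

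For (ii), let $y\in Y$ and $w'=[w_j]\in W_0$, and put $h_j=d_j(F(\cdot),w_j)$. Represent $y$ by points $z_j$ at which \eqref{eq:grad} holds for $h_j$. Then $\xi=\lim_\omega dh_j(z_j)$ satisfies (ii) for $w=G(y)$. By density and compactness, (ii) holds for all $w\in W_0$. Now apply Proposition \ref{prop:commute}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}, case (c)}
Put $P(a)=T^aw_0$ and $\Delta(y)=d\big(G(y),P(\hat\phi(y))\big)$. We show that $\Delta$ satisfies the hypothesis of Lemma \ref{lem:const}.

Fix $R$, and parameters $0<\eta<s<\theta<1$. Let $\psi=\theta^{-n}\psi_0(\cdot/\theta)$, where $\psi_0\ge0$ is a fixed smooth function with integral $1$, supported in the unit ball. For $a\in\R^n$, let $\bar a\in\eta\Z^n$ be obtained by rounding down each coordinate. Choose a representative $(w_{j,a})$ of $P(a)$ for each $a\in\eta\Z^n$, and put
\[
h_{j,a}=d_j(F(\cdot),w_{j,a}),\qquad u_j(z)=\int_{\R^n}\psi(a-\phi_j(z))\,h_{j,\bar a}(z)\,da.
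\]
On $U\cap B_j(R+1)$, this involves a fixed finite set of lattice points. Below, $C$ depends only on $n$ and $M$.

Since $P$ is $M$-Lipschitz, the ultralimit of $u_j$ is within $C\theta$ of $\Delta$. Moreover, for $\omega$-almost every $j$ we have $|h_{j,a}-h_{j,a'}|\le2M|a-a'|$ for the lattice points involved. As $\int\nabla\psi=0$ and $\int|\nabla\psi|\le C/\theta$, it follows that $u_j$ is $C$-Lipschitz.

Let $e=\pm e_i$. By the product rule and Lemma \ref{lem:grad}, for almost every $z\in\Omega_j\cap B_j(R)$ we have $du_j(z)e\le I_j(z)+(M+1)/m_j$, where
\begin{multline*}
I_j(z)=\int\psi(a-\phi_j(z))\,\frac{d_j(T_j^{se}F(z),w_{j,\bar a})-h_{j,\bar a}(z)}s\,da\\
-\int\partial_e\psi(a-\phi_j(z))\,h_{j,\bar a}(z)\,da.
\end{multline*}
Take any $z_j\in U\cap B_j(R)$, and put $y=[z_j]$, $b=\hat\phi(y)$ and $H(a)=d(G(y),P(a))$. The function $H$ is $M$-Lipschitz. By Lemma \ref{lem:action}, $d(T^{se}G(y),P(a))=H(a-se)$. Therefore
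\[
\lim_\omega I_j(z_j)=\int\psi(a-b)\,\frac{H(\bar a-se)-H(\bar a)}s\,da-\int\partial_e\psi(a-b)\,H(\bar a)\,da.
\]
Replacing $\bar a$ by $a$ changes this by at most $C\eta/s$. The result is $\int k(a-b)H(a)\,da$, where
\[
k=\frac{\psi(\cdot+se)-\psi}s-\partial_e\psi.
\]
The kernel $k$ has integral zero and support in $B(0,2\theta)$, and $\int|k|\le Cs/\theta^2$. So this last integral is at most $Cs/\theta$. As the points $z_j$ were arbitrary, we conclude that
\[
\lim_\omega\ \operatorname*{ess\,sup}_{\Omega_j\cap B_j(R)}|du_j|\le C\Big(\frac\eta s+\frac s\theta\Big).
\]
Recall that $\mu_j(B_j(R)\setminus\Omega_j)\to0$. Choosing first $\theta$, then $s$, then $\eta$ small, we obtain the hypothesis of Lemma \ref{lem:const}.

Thus $\Delta\equiv\Delta(o)=0$, that is, $G=P\circ\hat\phi$. By Theorem \ref{thm:known}(3), $d(P(v),P(0))=\|v\|_x$. Since $T$ is an isometric action, $d(P(a),P(b))=\|a-b\|_x$, and \eqref{eq:goal} follows.\qed

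\subsection{Uniformly convex spaces, and case (d)}
A Busemann space is a uniquely geodesic space whose geodesics form a convex bicombing. It is \emph{uniformly convex} if for every $\eps>0$ there is a $\delta>0$ such that, whenever $z_1,z_2\in B(z,r)$ and $d(z_1,z_2)\ge\eps r$, the midpoint of $z_1,z_2$ lies in $B(z,(1-\delta)r)$. All $\CAT(0)$ spaces have this property.

\begin{lemma}\label{lem:uc}
Lipschitz curves in a uniformly convex Busemann space are differentiable almost everywhere.
\end{lemma}

\begin{proof}
Let $c$ be Lipschitz, with metric speed $\lambda(t)$. By reversing time, it suffices to treat the sign $+$ in \eqref{eq:curve}. Where $\lambda(t)=0$ we take $q^+=c(t)$. Write $d_q=d(q,c(\cdot))$, and fix $\delta>0$.

We claim that for almost every $t$ with $\lambda(t)>0$, there is a $q\in c(\Q)$ with $d_q'(t)<-(1-\delta)\lambda(t)$. If not, let $t_0$ be a density point of the exceptional set which is a Lebesgue point of $\lambda$ and at which the metric speed exists. Take $q=c(t_1)$, with $t_1>t_0$ rational. Integrating $d_q'$ over $[t_0,t_1]$ gives
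\[
d(c(t_0),c(t_1))\le(1-\delta+o(1))\,\lambda(t_0)\,(t_1-t_0)\qquad\text{as }t_1\to t_0,
\]
a contradiction.

Given such $t$ and $q$, put $z=c(t)$, $z_1=c(t+s)$, and let $z_2$ be the point at distance $\lambda(t)s$ from $z$ on the geodesic to $q$. For small $s$, both $z_i$ lie in $B(z,(1+\delta)\lambda(t)s)$, and both satisfy $d(z_i,q)\le d(z,q)-(1-\delta)\lambda(t)s$. By convexity, so does their midpoint, which is therefore at distance at least $(1-\delta)\lambda(t)s$ from $z$. If $\delta$ is small, uniform convexity gives $d(z_1,z_2)\le\eps s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, case (d)]
Cover the separable set $F(A)$ by countably many $\CAT(\kappa)$ subsets. Differentiability at a density point of a subset of $A$ can be tested on that subset. So after rescaling we may assume that $Z$ is $\CAT(1)$. The Euclidean cone over $Z$ is $\CAT(0)$ \cite[II.3.14]{BH}. The inclusion of $Z$ in the cone changes a distance $t\le\pi$ to $2\sin(t/2)$, and this does not affect \eqref{eq:diff}. Now apply case (c) and Lemma \ref{lem:uc}. The map $P$ embeds the normed quotient of $(\R^n,\|\cdot\|_x)$ isometrically in a $\CAT(0)$ space, so the norm is Euclidean.
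\end{proof}

\section{Accessibility in analytic dimension one}\label{sec:one}

In this section we prove Theorem \ref{thm:access}(1). We use Section \ref{sec:prelim} with $F$ the identity map.

We may assume that $X$ is geodesic. Indeed, the length metric is bilipschitz to $d$, and it gives the same $\Lip\phi$ almost everywhere, since $\Lip\phi$ is the minimal generalized upper gradient \cite{Che}. The blow-up of the chart is $1$-Lipschitz into $T_xX$ \cite{CKS}. So a distinguished geodesic for the length metric is also one for $d$.

Let $x$ be generic, and multiply $\phi$ by a constant so that $\Lip\phi(x)=1$. Then $\hat\phi:Y\to\R$ is $1$-Lipschitz and $Y$ is geodesic. Write $\partial h=dh(1)$, so that $\Lip h=|\partial h|\Lip\phi$ almost everywhere on $U$. Since $\|1\|_z=1/\Lip\phi(z)$, we have $\Lip\phi\to1$ in $\mu_j$-measure on each $B_j(R)$. For $y\in Y$ put
\[
J(y)=\{z\in Y:\ d(y,z)=\hat\phi(z)-\hat\phi(y)\}.
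\]
Any geodesic from $y$ to a point of $J(y)$ extends to a distinguished geodesic, by attaching rays from Theorem \ref{thm:known}(3) at both ends.

\begin{lemma}\label{lem:future}
There is a $c>0$, depending only on the doubling and Poincar\'e constants, such that $\nu(J(y)\cap B(y,r))\ge c\,\nu(B(y,r))$ for all $y\in Y$ and $r>0$.
\end{lemma}

\begin{proof}
Let $y=[y_j]$ and $h_j=d_j(y_j,\cdot)-\phi_j+\phi_j(y_j)$. The limit $h$ is nonnegative, and its zero set is $J(y)$. Almost everywhere on $U$ we have $\partial h_j\le1/\Lip\phi-1$. So the positive part of $\partial h_j$ tends to zero in $L^1(U\cap B_j(R),\mu_j)$.

Let $\Phi:\R\to[0,1]$ be nonincreasing and $C^1$, and put $f_j=\Phi\circ h_j$, $f=\Phi\circ h$. The negative part of $\partial f_j$ tends to zero in the same sense. Let $r/2\le s<t\le r$, and let $\chi_j$ be a $(t-s)^{-1}$-Lipschitz cutoff function that equals $1$ on the $s$-ball about $y_j$ and vanishes outside the $t$-ball. By Lemma \ref{lem:div},
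\begin{align*}
\int\chi_j\Lip f_j\,d\mu_j&=\int_U\chi_j\,\partial f_j\,d\mu_j+o(1)=-\int_Uf_j\,\partial\chi_j\,d\mu_j+o(1)\\
&\le\int f_j\Lip\chi_j\,d\mu_j+o(1).
\end{align*}
Since $p=1$, there is a $\kappa>1$ such that $(\av_B|g|^\kappa)^{1/\kappa}\le C\operatorname{rad}(B)\av_B\Lip g$ for every small ball $B\subset X$ and every Lipschitz $g$ vanishing outside $B$ \cite[Thm.~5.51]{BB}. Apply this to $\chi_jf_j$ and pass to the limit. Spheres are null in a geodesic doubling space, so with $\bar\nu=\nu/\nu(B(y,r))$ we get
\[
\Big(\int_{B(y,s)}f^\kappa\,d\bar\nu\Big)^{1/\kappa}\le\frac{Cr}{t-s}\int_{B(y,t)}f\,d\bar\nu.
\]
The constant does not depend on $\Phi$, so we can run Moser's iteration. Applying the inequality to $\Phi^{\kappa^k}$, with $B_k=B(y,(1+2^{-k})r/2)$, gives
\[
\|f\|_{L^{\kappa^{k+1}}(B_{k+1},\bar\nu)}\le(C2^k)^{\kappa^{-k}}\|f\|_{L^{\kappa^k}(B_k,\bar\nu)}.
\]
Hence $\Phi(0)=f(y)\le C'\int_{B(y,r)}f\,d\bar\nu$. Finally, let $\Phi$ decrease to the characteristic function of $(-\infty,0]$.
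\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:access}(1)]
Let $\Sigma$ be a geodesic segment from $y$ to $y'$, and let $r=d(y,y')$. Call $z,z'\in\Sigma$ \emph{linked} if $J(z)\cap J(z')\cap B(y,2r)\ne\emptyset$. Linked points are joined by two segments of distinguished geodesics, each of length at most $3r$. The relation is closed, since $Y$ is proper.

By Lemma \ref{lem:future} and doubling, $\nu(J(z)\cap B(y,2r))\ge c'\nu(B(y,2r))$ for $z\in\Sigma$. So a maximal set $z_1,\dots,z_k$ of pairwise unlinked points has $k\le1/c'$. The closed sets $L_i=\{z\in\Sigma:z\text{ is linked to }z_i\}$ cover $\Sigma$. As $\Sigma$ is connected, $y$ and $y'$ are joined by a chain of distinct sets $L_i$ in which consecutive sets meet. This gives a path of at most $4k$ segments.
\end{proof}

\section{An example}\label{sec:example}

In this section we prove Theorem \ref{thm:access}(2) for $n=2$. For larger $n$, take the $\ell^2$ product with $[0,1]^{n-2}$. The space is built from stacks of planar sheets, glued at points which no straight line can visit in the order needed to climb the stack.

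\subsection{The construction}
Let $N_j=2^{j+1}$, $\lambda_0=1$ and $\lambda_j=\lambda_{j-1}/N_j$. Put $\mathcal K=\prod_{j\ge1}\{1,\dots,N_j\}$. We write points of $[0,1]^2\times\mathcal K$ as $(a,k)$, and call $k_j$ the $j$th \emph{digit}. Let
\[
s_0=(\tfrac14,\tfrac14),\qquad s_1=(\tfrac34,\tfrac14),\qquad s_2=(\tfrac14,\tfrac34).
\]
The \emph{gates} of level $j\ge1$ and type $i\in\Z/3$ are the points of $\lambda_j(\Z^2+s_i)\cap[0,1]^2$. Gates of level less than $j$ lie in $\lambda_j\Z^2$. So each gate has a unique level and type, and the gates of level at most $j$ are $\lambda_j/4$-separated.

Three gates of the same level and of different types are never collinear. Indeed, the determinant of $2(s_1-s_0+m)$ and $2(s_2-s_0+m')$ is odd for all $m,m'\in\Z^2$.

Let $\Gamma_j$ be obtained from the sheets $[0,1]^2\times\{(k_1,\dots,k_j)\}$ by the following gluing. If $a$ is a gate of level $l\le j$ and type $i$, identify $(a,k)$ with $(a,k')$ whenever $k_l\equiv i\pmod3$, $k_l'=k_l+1$, and the other digits agree. Let $\delta_j$ be the path metric of $\Gamma_j$, pulled back to $[0,1]^2\times\mathcal K$. The digit $k_{j+1}$ can be changed arbitrarily by moving between the three gates in one dyadic square of side $\lambda_{j+1}$. Hence
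\[
\delta_j\le\delta_{j+1}\le\delta_j+2\lambda_j.
\]
So $\delta_j$ increases to a continuous pseudometric $d\le\delta_j+3\lambda_j$. Let $X$ be the associated compact metric space, let $\phi(a,k)=a$, and let $\mu$ be the image of the product of Lebesgue measure and the uniform probability measures on the digits. The quotient map is injective off the gates, each sheet is isometrically embedded, and $\phi$ is $1$-Lipschitz.

\subsection{The Poincar\'e inequality and the chart}
Let $r$ be a power of $2$ with $\lambda_j\le r\le\lambda_{j-1}$. A \emph{cell} of size $r$ is defined by restricting $a$ to a closed dyadic square of side $r$, fixing $k_1,\dots,k_{j-1}$, and restricting $k_j$ to a dyadic block of $r/\lambda_j$ consecutive values. It has measure $r^3$ and diameter at most $Cr$, and it is the union of $8$ cells of size $r/2$.

A path of length $L$ in $\Gamma_j$ changes $k_j$ by at most $4L/\lambda_j+2$. If $L\le r$, it passes from one gate of level less than $j$ to a different one at most four times, and only boundedly many such gates are within reach. So an $r$-ball in $\Gamma_j$ meets boundedly many cells of size $r$. It follows that $X$ is Ahlfors $3$-regular. By following a geodesic in $\Gamma_j$, it also follows that two points of $X$ at distance at most $r$ are joined by a chain of boundedly many cells of size $r$, in which consecutive cells meet.

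Let $f:X\to\R$ be Lipschitz, and let $g=|\nabla_af|\le\Lip f$ be the norm of its gradient along the sheets. Consider a cell $\mathcal Q$ of size $r$, where $\lambda_j<r\le\lambda_{j-1}$, and fix the digits after the $j$th. The resulting slice of $\mathcal Q$ consists of planar squares of side $\lambda_j$, indexed by a cubic grid of side $r/\lambda_j$. Squares that are adjacent in the grid meet in $X$, along an edge or at a gate. By Morrey's inequality, the oscillation of $f$ on each square is at most $C\lambda_j(\av g^4)^{1/4}$, the average being taken over that square. The discrete Poincar\'e inequality for the grid then bounds the mean oscillation of $f$ on the slice by $Cr(\av g^4)^{1/4}$, with the average over the slice. Averaging over the fixed digits, we obtain
\[
|f_{\mathcal Q'}-f_{\mathcal Q}|\le Cr\Big(\av_{\mathcal Q}g^4\,d\mu\Big)^{1/4}
\]
for each subcell $\mathcal Q'$ of size $r/2$. Since $8^{1/4}<2$, summing over a nested sequence of cells gives the same bound for $|f(z)-f_{\mathcal Q}|$, for every $z\in\mathcal Q$. Using a chain of cells, we conclude that
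\begin{equation}\label{eq:morrey}
|f(z)-f(z')|\le C\,d(z,z')\Big(\av_{B(z,Cd(z,z'))}|\nabla_af|^4\,d\mu\Big)^{1/4}.
\end{equation}
Thus $X$ is a PI space with $p=4$. Applying \eqref{eq:morrey} to $f-\nabla_af(z)\cdot\phi$ at the Lebesgue points $z$ of $\nabla_af$ shows that $(X,\phi)$ is a chart. Almost everywhere $\Lip(\xi\circ\phi)=|\xi|$, so the norm on $TX$ is Euclidean.

\subsection{The blow-up}
Fix $x\in X$, and let $Y$ be a blow-up along a subsequence of $r_j=\sqrt{\lambda_j\lambda_{j-1}}$. Then $r_j/\lambda_j=\sqrt{N_j}\to\infty$. By the bound above on the change of $k_j$, the formula
\[
\zeta[z_j]=\lim_\omega\frac{\lambda_j}{r_j}\big(k_j(z_j)-k_j(x)\big)
\]
defines a $4$-Lipschitz function on $Y$. It is not constant, because changing the $j$th digit of $x$ by $\lceil\sqrt{N_j}\,\rceil$ moves $x$ by at most $Cr_j$.

Let $y=[z_j]$ and $y'=[z_j']$ lie on a distinguished geodesic, so that $d(y,y')=|\hat\phi(y)-\hat\phi(y')|$. Suppose that $\zeta(y)\ne\zeta(y')$. Define the \emph{excess} of a path in $\Gamma_j$ to be its length minus the distance between the planar projections of its endpoints. The excess of a path is at least the sum of the excesses of nonoverlapping subpaths.

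A geodesic in $\Gamma_j$ from $z_j$ to $z_j'$ has length $O(r_j)$ and excess $o(r_j)$, for $\omega$-almost every $j$. Along it, $k_j$ changes by at least $3c\,r_j/\lambda_j+6$ for some fixed $c>0$. So it contains at least $c\,r_j/\lambda_j$ nonoverlapping subpaths, each visiting gates of level $j$ of all three types. At least half of these subpaths have length at most $C\lambda_j$. Up to translation and scaling, the corresponding triples of gates form a fixed finite set of nondegenerate triangles. Hence each of these subpaths has excess at least $c'\lambda_j$, with $c'>0$ independent of $j$. The total excess is then at least $cc'r_j/2$, a contradiction.

Therefore $\zeta$ is constant on every distinguished geodesic. This proves Theorem \ref{thm:access}(2).\qed

\end{document}
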